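\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{step}{Step}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Sh}{\mathsf{Sh}}
\DeclareMathOperator{\Sym}{\mathsf{Sym}}
\DeclareMathOperator{\FSym}{\mathsf{FSym}}
\DeclareMathOperator{\Alt}{\mathsf{Alt}}
\DeclareMathOperator{\Bx}{\mathsf{Box}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\nb}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Rigidity of point stabilizers and Houghton's second group]{Quasi-isometric rigidity of point stabilizers and Houghton's second group}
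\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $H$ be a finitely generated group quasi-isometric to Houghton's group $\FSym(\Z)\rtimes\Z$; must the two groups be virtually isomorphic? We prove that they must.

We work with the lampshuffler $\Sh(B)=\FSym(B)\rtimes B$ over an arbitrary infinite finitely generated group $B$. The first part of the article shows that quasi-isometries between lampshufflers match the cosets of their point stabilizers, with uniform constants. It follows that $\Sh(B)$ and $\Sh(B')$ are quasi-isometric exactly when $B$ and $B'$ are bi-Lipschitz equivalent.

The second part shows that a group quasi-isometric to $\Sh(B)$ acts on these cosets with locally finite kernel, and realizes all even finitary permutations of them. For $B=\Z$ this leads to rigidity. For $B=\Z^2$ we show that rigidity fails.
\end{abstract}

\maketitle

\section{Introduction}

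Let $B$ be an infinite finitely generated group with a word metric $d$. Write $\FSym(B)$ for the group of finitely supported permutations of $B$, and $\Alt(B)$ for its subgroup of even permutations. The \emph{lampshuffler} $\Sh(B)=\FSym(B)\rtimes B$ is the subgroup of $\Sym(B)$ generated by $\FSym(B)$ and the left translations. The permutation $q\mapsto f(cq)$ is written $x=(f,c)$. One pictures a \emph{label} $f(q)$ lying at each \emph{position} $q\in B$, and a \emph{cursor} standing at $\pi(x)=c$. The position of the label $\ell$ is $p_\ell(x)=f^{-1}(\ell)$.

The group $\Sh(\Z)$ is the second Houghton group~\cite{Ho78}. It is elementary amenable, but it is not finitely presented, virtually solvable or residually finite.

Two groups are \emph{virtually isomorphic} if they become isomorphic after passing to finite index subgroups and then to quotients by finite normal subgroups. We consider the two basic quasi-isometry problems for lampshufflers: to classify them, and to describe the groups quasi-isometric to them. The closest earlier results are the following.
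\begin{itemize}
\item Eskin, Fisher and Whyte~\cite{EFW13} classified the lamplighters $F\wr\Z$ with $F$ finite. A group quasi-isometric to a lamplighter need not be virtually isomorphic to it, as Dyubina had observed~\cite{Dy00}.

\item Genevois and Tessera~\cite{GT21} classified lamplighters over one-ended finitely presented groups. They also found subgroups resembling the base in any group quasi-isometric to such a lamplighter. Results for infinite lamp groups appear in~\cite{BGT24}.

\item In~\cite{GT24} the same authors showed that two lampshufflers are quasi-isometric exactly when their bases are bi-Lipschitz equivalent, under a hypothesis on the bases that holds for one-ended finitely presented groups. It excludes $\Z$ and free groups. See~\cite{CD26,Du26} for later developments.

\item Burillo, Cleary, Martino and R\"over~\cite{BCMR16} computed the abstract commensurators of the Houghton groups and embedded them in the quasi-isometry groups.
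\end{itemize}
To our knowledge, the groups quasi-isometric to a lampshuffler had not been determined for any base. Our main result does so for $\Z$.

\begin{theorem}\label{thm:houghton}
Every finitely generated group quasi-isometric to $\FSym(\Z)\rtimes\Z$ is virtually isomorphic to $\FSym(\Z)\rtimes\Z$.
\end{theorem}

The analogous statement for $\Z^2$ is false, see \cref{ex:plane}. The following part of it holds over every base.

\begin{theorem}\label{thm:structure}
Let $B$ be an infinite finitely generated group and let $H$ be a finitely generated group quasi-isometric to $\Sh(B)$. Then there is a homomorphism $\lambda\colon H\to\Sym(B)$ whose kernel is locally finite and whose image contains $\Alt(B)$. In particular, $H$ satisfies no law.
\end{theorem}

Both theorems rest on the fact that the cursor and the individual labels can be recovered from the coarse geometry.

\begin{theorem}\label{thm:labels}
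Let $B$ and $B'$ be infinite finitely generated groups. For all $L,C$ there is $M$ with the following property. For every $(L,C)$-quasi-isometry $\varphi\colon\Sh(B)\to\Sh(B')$ there are an $(M,M)$-quasi-isometry $\beta\colon B\to B'$ and a bijection $\lambda\colon B\to B'$ such that
\[
d\bigl(\pi(\varphi x),\beta(\pi x)\bigr)\le M\quad\text{and}\quad d\bigl(p_{\lambda\ell}(\varphi x),\beta(p_\ell x)\bigr)\le M
\]
for all $x\in\Sh(B)$ and all labels $\ell\in B$.
\end{theorem}

Our strategy comes from Mart\'inez-Pedroza and S\'anchez Salda\~na~\cite{MS22}, who trace it to Schwartz and to Kapovich and Leeb. Suppose that all quasi-isometries of a group permute a locally finite family of cosets, with uniform constants. Any quasi-isometric group then quasi-acts on the family, and local finiteness forces the coarse stabilizers to be large subgroups. Such families are called \emph{qi-characteristic}. \Cref{thm:labels} shows that the cosets of a point stabilizer in $\Sh(B)$ form one, see \cref{cor:characteristic}. We apply the stabilizer argument to many cosets at once. A set of $n$ labels can be arranged in $n!$ ways, whereas a uniform quasi-isometry of $B$ has only exponentially many restrictions to a connected set of size $n$. The resulting stabilizers are so large that they must contain finitary permutations.

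To prove \cref{thm:labels}, we first observe that shuffling about $\sqrt R$ labels near the cursor produces almost isometric squares of side $R$. Plane topology restricts the images of these squares, and this controls the cursor up to a sublinear error. We then make the error bounded, and finally follow one label as it is carried to infinity. The statement about squares is a relative, at a single scale, of the embedding theorem of~\cite{GT21}, but it requires no finite presentation.

As a first application, the classification in~\cite{GT24} holds with no hypothesis on the bases.

\begin{corollary}\label{cor:classification}
Let $B$ and $B'$ be infinite finitely generated groups. Then $\Sh(B)$ and $\Sh(B')$ are quasi-isometric if and only if $B$ and $B'$ are bi-Lipschitz equivalent.
\end{corollary}

\begin{proof}
Let $\varphi$ be a quasi-isometry and write $\varphi(\id,1)=(g,c)$. By \cref{thm:labels}, the bijection $g^{-1}\lambda$ is at bounded distance from $\beta$, so it is bi-Lipschitz. The converse is \cref{rem:bilipschitz}.
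\end{proof}

\subsection*{Organization}
\Cref{sec:geometry} describes the metric of a lampshuffler. \Cref{sec:sublinear,sec:bounded} control the cursor, and \cref{sec:labels} completes the proof of \cref{thm:labels}. \Cref{sec:groups} proves \cref{thm:structure,thm:houghton}. Examples showing the limits of these results are in \cref{sec:examples}.

\section{The geometry of lampshufflers}\label{sec:geometry}

This section sets up a convenient metric and its elementary properties.

Fix a finite symmetric generating set $S$ of $B$ with $1\notin S$. A subset $U\subseteq B$ is \emph{connected} if it spans a connected subgraph of the Cayley graph, and $\nb_r(U)$ is its closed $r$-neighborhood. We call $x=(f,c)\in\Sh(B)$ a \emph{state} and $f$ its \emph{configuration}. The set $\{f\}\times B$ is a \emph{leaf}.

The group $\Sh(B)$ is generated by $S$ and the transpositions $(1\ s)$ for $s\in S$. Right multiplication by $s$ moves the cursor from $c$ to $cs$. Right multiplication by $(1\ s)$ exchanges the labels at $c$ and $cs$. A \emph{path} of states is an edge path for these generators.

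Let $\Delta(x,y)$ be the set of positions at which $x$ and $y$ carry different labels; we use the same notation for configurations. Let $\mathsf t(x,y)$ be the length of a shortest path in $B$ from $\pi x$ to $\pi y$ that visits all of $\Delta(x,y)$. Put
\[
d(x,y)=\mathsf t(x,y)+\sum_{\ell}d(p_\ell x,p_\ell y).
\]
This is a left-invariant metric on $\Sh(B)$, and we use it throughout.

\begin{lemma}
The metric $d$ is bi-Lipschitz equivalent to the word metric.
\end{lemma}
\begin{proof}
Adjacent states are at distance at most $4$. Conversely, in at most $5k$ moves one can exchange the labels at two positions at distance $k$ while taking the cursor from one to the other. So a cyclic permutation can be carried out, and the cursor returned, in at most $6$ times its total displacement. To go from $x$ to $y$, follow a path realizing $\mathsf t(x,y)$ and carry out each cycle when it is first met.
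\end{proof}

\begin{remark}\label{rem:bilipschitz}
A bi-Lipschitz bijection $b\colon B\to B'$ induces a bi-Lipschitz bijection $\Sh(B)\to\Sh(B')$, namely $(f,c)\mapsto(bfb^{-1},b(c))$.
\end{remark}

\begin{lemma}\label{lem:basic}
Let $x,y,u,v$ be states.
\begin{enumerate}
\item\label{it:local} The maps $\pi$ and $p_\ell$ are $1$-Lipschitz, and $\Delta(x,y)\subseteq\nb_{d(x,y)}(\pi x)$.
\item\label{it:path} If a connected set $U$ contains $\pi x$, $\pi y$ and $\Delta(x,y)$, then $x$ and $y$ are joined by a path whose cursors and exchanges all lie in $U$.
\item\label{it:exchange} If $\Delta(x,y)\subseteq\nb_\rho(q)$ and $\Delta(u,v)\cap\nb_{3\rho}(q)=\emptyset$, then
\[ d(x,y)\le 2d(x,u)+2d(y,v)+d(\pi x,\pi y).\]
\end{enumerate}
\end{lemma}
\begin{proof}
The first item is immediate. The second holds because $\FSym(U)$ is generated by transpositions of adjacent points.

For the third, $\Delta(x,y)\subseteq\Delta(x,u)\cup\Delta(y,v)$, so $\mathsf t(x,y)\le2\mathsf t(x,u)+2\mathsf t(y,v)+d(\pi x,\pi y)$. Let $\ell$ be a label with $p_\ell x\ne p_\ell y$. Both positions lie in $\nb_\rho(q)$. If $p_\ell u\in\nb_{3\rho}(q)$ then $p_\ell u=p_\ell v$, and otherwise $d(p_\ell x,p_\ell u)>2\rho$. In either case $d(p_\ell x,p_\ell y)\le d(p_\ell x,p_\ell u)+d(p_\ell y,p_\ell v)$. Now sum over $\ell$.
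\end{proof}

For $g\in\FSym(B)$ put $\|g\|=\sum_q d(q,gq)$.

\begin{lemma}\label{lem:factor}
Let $N\subset B$ be finite and $g\in\FSym(B)$. Then $g=g_1g'$, where $g_1$ fixes $N$ pointwise and each cycle of $g'$ has at most one point outside $N$. Both factors are supported in the support of $g$, and $\|g_1\|,\|g'\|\le2\|g\|$.
\end{lemma}
\begin{proof}
Let $g_1$ be the identity on $N$ and the first return map of $g$ on $B\setminus N$. Then $\|g_1\|\le\|g\|$. A nontrivial cycle of $g'=g_1^{-1}g$ is either a cycle of $g$ inside $N$, or a maximal run of a $g$-orbit in $N$ together with the point preceding it.
\end{proof}

\begin{remark}[Constants]
In \cref{sec:sublinear,sec:bounded,sec:labels} we fix an $(L,C)$-quasi-isometry $\varphi\colon X=\Sh(B)\to X'=\Sh(B')$ and put $\theta=\pi\circ\varphi$. After enlarging $L$ and $C$, there is an $(L,C)$-quasi-isometry $\bar\varphi\colon X'\to X$ such that both compositions are within $C$ of the identity. Constants in $O(\cdot)$, and constants called $E,E_0,E_1,\dots$, depend only on $L,C,B,B'$. The latter are chosen afresh in each proof. A family of quasi-isometries is \emph{uniform} if its constants are $O(1)$.
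\end{remark}

\section{Sublinear control of the cursor}\label{sec:sublinear}

We first show that a large square in a lampshuffler either barely moves the cursor or stays close to a leaf. Give $Q=[0,1]^2$ the $\ell^1$-metric. We use two standard facts of topology~\cite[\S\S46, 57]{Ku68}. If $U\subseteq Q$ is connected and $D$ is a component of $Q\setminus U$, then $Q\setminus D$ is connected. Also, $Q$ is \emph{unicoherent}: two closed connected sets covering $Q$ have connected intersection.

\begin{proposition}\label{prop:squares}
For all $K\ge1$ and $\eps>0$ there is $\eta>0$ with the following property. Suppose that $R>0$ and that $\Psi\colon Q\to\Sh(B)$ satisfies
\[
K^{-1}R|z-w|-\eta R\le d(\Psi z,\Psi w)\le KR|z-w|+\eta R
\]
for all $z,w$. Then either $\pi\Psi(Q)$ has diameter at most $\eps R$, or there is a configuration $f$ such that $d(\Psi z,(f,\pi\Psi z))\le\eps R$ for all $z\in Q$.
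\end{proposition}

\begin{proof}
Suppose that $\Psi_n,R_n$ are counterexamples with $\eta_n\to0$. For any sequence $q_n\in B$, the functions $\min\{1,d(\pi\Psi_nz,q_n)/R_n\}$ converge uniformly, along a subsequence, to a Lipschitz function $F$ on $Q$. It is not identically zero, because the first alternative fails. Joining points by fine chains and applying \cref{lem:basic}\eqref{it:local} gives two observations, valid along the subsequence.
\begin{enumerate}
\item[(a)] If $u,v$ lie in one component of $\{F>0\}$, there is $\delta>0$ such that $\Delta(\Psi_nu,\Psi_nv)$ misses $\nb_{\delta R_n}(q_n)$ for all large $n$.
\item[(b)] If $z,w$ lie in a connected subset of $\{F=0\}$, then for every $\delta>0$ we have $\Delta(\Psi_nz,\Psi_nw)\subseteq\nb_{\delta R_n}(q_n)$ for all large $n$.
\end{enumerate}

\setcounter{step}{0}
\begin{step}
The set $\{F>0\}$ is connected and dense in $Q$.
\end{step}
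Let $U$ be one of its components and let $D$ be a component of $Q\setminus U$. By unicoherence, $\partial D=D\cap\overline{Q\setminus D}$ is connected. It lies in $\partial U$, where $F$ vanishes. For $z,w\in\partial D$ and $u,v\in U$, the two observations and \cref{lem:basic}\eqref{it:exchange} give, in the limit,
\[
K^{-1}|z-w|\le2K|z-u|+2K|w-v|.
\]
Letting $u\to z$ and $v\to w$ shows that $\partial D$ is a single point. No point separates $Q$, so $D=\partial D$. Hence $Q\setminus U\subseteq\partial U$, as required.

\begin{step}
There are $\delta_n\to0$ and, for large $n$, configurations $f_n$ such that every $\Psi_nz$ agrees with $f_n$ outside $\nb_{\delta_nR_n}(\pi\Psi_nz)$.
\end{step}
Fix $\delta>0$. We claim that for large $n$ and every $q$, all the states $\Psi_nz$ with $d(\pi\Psi_nz,q)>\delta R_n$ carry the same label at $q$. Otherwise there are counterexamples $q_n$, $z_n\to z$, $w_n\to w$ along a subsequence. Then $F(z),F(w)>0$. By Step~1 and (a), $\Psi_nz$ and $\Psi_nw$ agree at $q_n$ for large $n$. By \cref{lem:basic}\eqref{it:local}, so do $\Psi_nz_n$ and $\Psi_nw_n$, a contradiction.

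The claim therefore holds with $\delta$ replaced by some sequence $\delta_n\to0$. Let $f_n(q)$ be the common label. The set $\pi\Psi_n(Q)$ has diameter greater than $\eps R_n$ and is connected by steps of size $o(R_n)$. So two balls of radius $\delta_nR_n$ cannot cover it, and $f_n$ is everywhere defined and injective. As it agrees with a configuration outside a finite set, it is a configuration.

\medskip
Since the second alternative fails, there are $z_n$ with $d(\Psi_nz_n,y_n)>\eps R_n$, where $q_n=\pi\Psi_nz_n$ and $y_n=(f_n,q_n)$. We may assume that $z_n\to z$ and that the limit $F$ exists for these $q_n$. By Step~1, choose $u$ with $F(u)>0$ and $|u-z|<\eps/4K$. For large $n$, the set $\Delta(\Psi_nz_n,y_n)$ lies in $\nb_{\delta_nR_n}(q_n)$, while $\Delta(\Psi_nu,y_n)$ misses $\nb_{3\delta_nR_n}(q_n)$. \Cref{lem:basic}\eqref{it:exchange} gives
\[ d(\Psi_nz_n,y_n)\le2d(\Psi_nz_n,\Psi_nu)\le(\eps/2+o(1))R_n,\]
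a contradiction.
\end{proof}

\begin{proposition}\label{prop:sublinear}
For every $\eps>0$ there is $C_\eps$, depending only on $\eps,L,C,B,B'$, such that for all $x,y\in X$,
\begin{align}
d(\theta x,\theta y)&\le L\,d(\pi x,\pi y)+\eps\,d(x,y)+C_\eps,\label{eq:sub1}\\
d(\pi x,\pi y)&\le L\,d(\theta x,\theta y)+\eps\,d(x,y)+C_\eps.\label{eq:sub2}
\end{align}
\end{proposition}

\begin{proof}
The second inequality follows from the first for $\bar\varphi$. By moving the cursor of $y$ to $\pi x$, it suffices to prove the first when $\pi x=\pi y$.

Fix $\eps<1/(20L)$. Let $k$ be an integer, large in terms of $\eps,L,C,B'$, and put $r=2k$ and $R=2k^2$. Take a geodesic $1=a_0,a_1,\dots,a_{2k}$ in $B$, and for $t\in[0,1]$ let
\[
\sigma_t=\prod_{1\le i\le kt}(a_i\ a_{i+k}),\qquad \gamma_x(t)=\varphi(x\sigma_t).
\]
The permutation $\sigma_t$ is supported in $\nb_r(1)$. We have $d(\sigma_s,\sigma_t)=R|s-t|+O(k)$ and $d(\sigma_0,\sigma_1)\ge R$.

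\setcounter{step}{0}
\begin{step}
For every $x\in X$, the set $\pi\gamma_x([0,1])$ has diameter at most $3\eps R$.
\end{step}
Call $x$ \emph{vertical} if this holds. Call it \emph{horizontal} if there is $f$ with $d(\gamma_x(t),(f,\pi\gamma_x(t)))\le3\eps R$ for all $t$. In the horizontal case the cursors of $\gamma_x(0)$ and $\gamma_x(1)$ are at distance at least $R/L-C-6\eps R>6\eps R$. So $x$ is not vertical, and $f$ is unique by \cref{lem:basic}\eqref{it:local}.

Let $b\in B$ satisfy $2r<d(1,b)\le2r+3$. Let $h$ be the identity or a generating transposition, and put $y=xhb$. The permutations $\sigma_s$ and $b\sigma_tb^{-1}$ have disjoint supports, so
\[
\Psi(s,t)=\varphi(x\sigma_sb\sigma_tb^{-1})
\]
satisfies the hypothesis of \cref{prop:squares} with $K=L$. We have $\Psi(s,0)=\gamma_x(s)$. Since $h$ commutes with $b\sigma_tb^{-1}$, we also have $d(\Psi(0,t),\gamma_y(t))=O(k)\le\eps R$. Thus $x$ and $y$ are both vertical, or both horizontal with the same $f$.

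The elements $hb$ generate $\Sh(B)$. So either all states are vertical, or $\varphi(X)$ lies in a bounded neighborhood of one leaf. The latter is impossible, because $\varphi$ is coarsely surjective.

\begin{step}
Suppose that $\pi x=\pi y=c$, that $\Delta(x,y)$ misses $\nb_r(c)$, and that $d(x,y)\le R/(10L^2)$. Then $d(\theta x,\theta y)\le16\eps R$.
\end{step}
Consecutive points $\gamma_x(i/k)$ are at distance at most $\eps R$. By Step~1, $\Delta(\gamma_x(0),\gamma_x(1))\subseteq\nb_{4\eps R}(\theta x)$, and likewise for $y$. Moreover $d(x\sigma_1,y\sigma_1)=d(x,y)$. If the assertion fails, \cref{lem:basic}\eqref{it:exchange} gives
\[
R/L-C\le d(\gamma_x(0),\gamma_x(1))\le4\bigl(R/(10L)+C\bigr)+3\eps R,
\]
which is false for large $k$.

\begin{step}
If $\pi x=\pi y$ and $d(x,y)\le R/(30L^2)$, then $d(\theta x,\theta y)\le54\eps R$.
\end{step}
Write $x=(f,c)$ and $y=(fg,c)$. Choose three disjoint balls $N_i=\nb_r(c_i)$ with $d(c,c_i)\le5r$. Factor $g=g_1g'$ by \cref{lem:factor} with $N=N_1$. Write $g'=g_2g_3$, where $g_2$ is the product of the cycles missing $N_2$. Then the support of $g_i$ misses $N_i$ for $i=1,2,3$.

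Consecutive states among $x$, $(fg_1,c)$, $(fg_1g_2,c)$, $y$ are at distance at most $2d(x,y)$. Moving both cursors of the $i$th pair to $c_i$ changes their distance, and each value of $\theta$, by $O(k)$. By Step~2, each pair contributes at most $18\eps R$.

\medskip
Taking the least admissible $k$ in Step~3 bounds $d(\theta x,\theta y)$ by $O(\eps)d(x,y)$ plus a constant depending on $\eps$. As $\eps$ is arbitrary, this proves the proposition.
\end{proof}

\section{Bounded control of the cursor}\label{sec:bounded}

For a configuration $f$, define $\beta_f\colon B\to B'$ by $\beta_f(c)=\theta(f,c)$. In this section we show that $\beta_f$ is independent of $f$ up to a bounded error.

\begin{lemma}\label{lem:uniform}
The maps $\beta_f$ are uniform quasi-isometries.
\end{lemma}
\begin{proof}
They are uniform quasi-isometric embeddings by \eqref{eq:sub2} with $\eps=1/2$. Given $q\in B'$, choose $x=(f,c)$ in the leaf of $f$ so as to minimize $D=d(\theta x,q)$. Move the cursor of $\varphi x$ to $q$ and apply $\bar\varphi$. The resulting state $y$ has $d(x,y)\le LD+2C$ and $d(\theta y,q)\le C$. Apply \eqref{eq:sub1} to $y$ and $(f,\pi y)$ with $\eps=1/(4L)$. This gives $D\le D/2+O(1)$, so $D=O(1)$.
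\end{proof}

\begin{proposition}\label{prop:stable}
There is $E$ with the following property. If $\Delta(f,g)$ lies in a connected set $U$ and $d(c,U)\ge E$, then $d(\beta_fc,\beta_gc)=O(1)$.
\end{proposition}

\begin{proof}
Put $q=\beta_fc$. For each configuration $k$, choose $P(k)\in B$ with $d(\beta_kP(k),q)=O(1)$, taking $P(f)=c$. It suffices to show that $d(P(g),c)=O(1)$. Applying \eqref{eq:sub2} to $(k,P(k))$ and $(k',P(k'))$, we obtain for each $\eps>0$ a constant $C'_\eps$ such that
\begin{equation}\label{eq:P}
d(P(k),P(k'))\le\eps\bigl[d(b,P(k))+d((k,b),(k',b))\bigr]+C'_\eps
\end{equation}
for all $k,k',b$. Let $v(x)$ be the label at $q$ in $\varphi x$. By \cref{lem:basic}\eqref{it:local} and \cref{lem:uniform}, there is $E_0$ such that $v$ can change along an edge at $(k,b)$ only if $d(b,P(k))\le E_0$.

\setcounter{step}{0}
\begin{step}
There are constants $\rho$ and $E_1$ such that, whenever $d(b,P(k))\ge\rho$, some $h\in\FSym(B)$ satisfies
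\[ v(k,b)\ne v(kh,b)\quad\text{and}\quad d\bigl((k,P(k)),(kh,P(k))\bigr)\le E_1.\]
\end{step}
The estimates below are uniform as $\rho\to\infty$. Let $b_0$ be the point at distance $\rho$ from $P(k)$ on a geodesic to $b$, and put $x=(k,b_0)$. Then $d(\theta x,q)$ is comparable to $\rho$. Obtain $z$ from $\varphi x$ by exchanging the label at $q$ with a neighboring one, and write $\bar\varphi z=(kh,b_1)$.

We have $d(x,\bar\varphi z)=O(\rho)$, so \eqref{eq:sub2} gives $d(b_0,b_1)=o(\rho)$. Hence $\varphi(kh,b_0)$ is within $o(\rho)$ of $z$ and has the same label at $q$. Thus $v(kh,b_0)\ne v(k,b_0)$. By \eqref{eq:P}, $d(P(k),P(kh))=o(\rho)$. So $v$ stays constant in both leaves as the cursor follows the geodesic from $b_0$ to $b$. Fix a large $\rho$; then $E_1=O(\rho)$ works.

\medskip
Let $K$ be a constant, large compared with $\rho,E_0,E_1$. Call a state $(j,e)$ \emph{safe for} $a\in B$ if $d(e,P(j))\ge\frac12d(e,a)\ge K$.

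\begin{step}
There is $E_2$ such that, if $(k,b)$ and $(k',b)$ are joined by a path of states safe for both $P(k)$ and $P(k')$, then $d(P(k),P(k'))\le E_2$.
\end{step}
Put $a=P(k)$ and $\delta=d(a,P(k'))$, and take $h$ from Step~1. It is supported in $\nb_{E_1}(a)$, far from the cursors of the path. So replacing each state $(j,e)$ by $(jh,e)$ gives another path. Safety implies $d(a,P(j))\le3d(e,P(j))$. By left invariance $d((j,a),(jh,a))\le E_1$, so \eqref{eq:P} gives
\[
d(P(j),P(jh))\le\tfrac1{10}d(a,P(j))+O(1)\le\tfrac3{10}d(e,P(j))+O(1).
\]
Hence $d(e,P(jh))>E_0$, and $v$ is constant on both paths. It follows that $v(k',b)\ne v(k'h,b)$.

Let $\alpha$ be a geodesic from $b$ to $a$. Then $v$ changes along $\alpha$ in the leaf of $k'$, or between $(k',a)$ and $(k'h,a)$, or along $\alpha$ in the leaf of $k'h$. So $\alpha$ passes within $O(1)$ of $P(k')$ or of $P(k'h)$. In either case it passes within $\delta/10+O(1)$ of $P(k')$. Therefore
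\[
d(b,P(k'))\le d(b,P(k))-\tfrac45\delta+O(1).
\]
Adding the same inequality with $k$ and $k'$ exchanged gives $\delta=O(1)$.

\begin{step}
If $E$ is large compared with $K$ and $E_2$, then $d(P(g),c)\le E_2$.
\end{step}
Choose configurations $f=k_0,\dots,k_n=g$, each obtained from the previous one by transposing two adjacent positions in $U$. By induction on $n$, assume that $d(P(k_i),c)\le E_2$ for $i<n$. Let $b$ be one of the last two transposed positions. By \eqref{eq:P},
\[ d(P(k_{n-1}),P(k_n))\le\tfrac15d(b,P(k_{n-1})).\]
So Step~2 applies to the edge from $(k_{n-1},b)$ to $(k_n,b)$, and $d(P(k_n),c)\le2E_2$.

Now all the $P(k_i)$ lie within $2E_2$ of $c$. A path from $(k_0,b)$ to $(k_n,b)$ through these configurations, with cursor in $U$, is therefore safe for $c$ and for $P(k_n)$. A second application of Step~2 gives $d(P(k_n),c)\le E_2$.
\end{proof}

\begin{proposition}\label{prop:cursor}
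We have $d(\beta_fc,\beta_gc)=O(1)$ for all $f,g,c$. If $B=B'=\Z$, then $\beta_f$ is within $O(1)$ of an isometry.
\end{proposition}

\begin{proof}
By \cref{prop:stable}, $\beta_f$ and $\beta_g$ agree up to $O(1)$ outside a finite set. We distinguish cases according to the number of ends of $B$.

\emph{One end.} There is $E_1$ such that, for every $c$, the complement of $N=\nb_{E_1}(c)$ lies in a connected set at distance at least $E$ from $c$. Factor $f^{-1}g=g_1g'$ by \cref{lem:factor}. \Cref{prop:stable} gives $d(\beta_fc,\beta_{fg_1}c)=O(1)$.

The permutation $g'$ is a product of at most $2|N|$ transpositions. For each transposition, some $c'$ within $O(1)$ of $c$ is at distance more than $E_1$ from both transposed points. By \cref{prop:stable}, that transposition changes the image of $c'$ by $O(1)$, and hence the image of $c$ by $O(1)$.

\emph{Infinitely many ends.} Compose $\beta_f$ with a quasi-inverse of $\beta_g$. This gives a uniform quasi-isometry $\psi$ of $B$ that is within $O(1)$ of the identity outside a finite set. Choose $\rho=O(1)$ such that $B\setminus\nb_\rho(c)$ has at least three unbounded components. Take very distant points $b_1,b_2,b_3$ in three of them.

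A ball $N$ of radius $O(1)$ about $\psi(c)$ separates the $\psi(b_i)$ from one another, and hence also the $b_i$. If $N$ missed $\nb_\rho(c)$, it would lie in one complementary component. Two of the $b_i$ could then be joined through $\nb_\rho(c)$ without meeting $N$. Hence $d(c,\psi c)=O(1)$.

\emph{Two ends.} By \cref{lem:uniform}, $B'$ has two ends as well. Both groups are bi-Lipschitz equivalent to $\Z$, so by \cref{rem:bilipschitz} we may assume $B=B'=\Z$.

Let $a<b$, and let $J$ be the interval spanned by $a'=\beta_f(a)$ and $b'=\beta_f(b)$. If $\Delta(f,k)\subseteq[a,b]$, then \cref{prop:stable}, applied at $a-E$ and $b+E$, shows that $\beta_k$ agrees with $\beta_f$ up to $O(1)$ at $a$ and $b$. So $\beta_k([a,b])\subseteq\nb_{O(1)}(J)$. By \cref{lem:basic}, the images of the $(b-a+1)!$ states $(k,a)$ all agree outside $\nb_{O(1)}(J)$. Their cursors are within $O(1)$ of $a'$, and the fibers of $\varphi$ have size $O(1)$. Thus $(b-a+1)!\le O(1)\,(|J|+O(1))!$, which gives
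\begin{equation}\label{eq:expand}
b-a\le|b'-a'|+O(1).
\end{equation}

Write $\varphi(f,a)=(f_1,a')$ and $\varphi(f,b)=(f_2,b')$. Then $\Delta(f_1,f_2)\subseteq\nb_{O(1)}(J)$. By \cref{prop:stable} for $\bar\varphi$, the cursor of $\bar\varphi(f_1,b')$ is within $O(1)$ of that of $\bar\varphi(f_2,b')$, and hence of $b$. The cursor of $\bar\varphi(f_1,a')$ is within $O(1)$ of $a$. So \eqref{eq:expand} for $\bar\varphi$ gives $|b'-a'|\le b-a+O(1)$.

Hence every $\beta_f$ is within $O(1)$ of an isometry. Two such maps that agree up to $O(1)$ outside a finite set do so everywhere.
\end{proof}

\section{Quasi-isometry invariance of labels}\label{sec:labels}

\begin{proof}[Proof of \cref{thm:labels}]
Let $\beta=\beta_{\id}$. The first inequality is \cref{prop:cursor}. The corresponding map $\bar\beta$ for $\bar\varphi$ is a uniform quasi-inverse of $\beta$.

It is convenient to follow both sets of labels in $B$. Let $Z$ be the union of the Cayley graphs of $X$ and $X'$, with extra edges from $x$ to $\varphi x$ and from $x'$ to $\bar\varphi x'$. A vertex $z$ determines a state of $X$ and a state of $X'$, namely $z$ itself and its image under $\varphi$ or $\bar\varphi$. The first state gives a position in $B$ to each label of $X$. The second, followed by $\bar\beta$, gives a position in $B$ to each label of $X'$. The cursor of $z$ is $\pi z$ or $\bar\beta\pi z$, according as $z$ lies in $X$ or $X'$. By the first inequality and \cref{lem:basic}\eqref{it:local}, there is $E$ such that:
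\begin{itemize}
\item[$(*)$] along an edge issuing from $z$, the cursor moves by at most $E$, and no label at distance more than $E$ from the cursor of $z$ moves.
\end{itemize}
Note that the cursor can follow any path of $B$, up to $O(1)$, while staying in $X'$.

Fix a label $m$ of $X'$ and a bi-infinite geodesic $\gamma$ in $B$ with $\gamma(0)=\bar\beta(m)$. Let $x'_0=(\id,m)$. For large $|n|$, obtain $x'_n$ from $x'_0$ by exchanging the labels at $m$ and $q_n=\beta\gamma(n)$. Put $x_n=\bar\varphi x'_n$. By $(*)$, there is $E_1$ such that $\Delta(x_0,x_n)\subseteq\nb_{E_1}(\gamma[0,n])$.

\setcounter{step}{0}
\begin{step}
There are a label $\ell$ of $X$ and an infinite set $I\subseteq\N$ such that both $p_\ell(x_n)$ and $p_\ell(x_{-n})$ tend to infinity as $n\to\infty$ in $I$.
\end{step}
At $x_n$, the label $m$ is within $O(1)$ of $\gamma(n)$. Choose $E_2$ exceeding this bound by more than $E$. Let $U_n$ be the component of $B\setminus\nb_{E_2}(\gamma(n))$ containing $\gamma(0)$, and let $V_n=B\setminus U_n$. The sets $V_n$ are connected and eventually miss any given bounded set.

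Let $n$ be large. The connected set $\nb_{E_2}(\gamma(n))\cup\gamma[0,n]$ lies in $U_{-n}$. Therefore the connected set $V_{-n}\cup\gamma[-n,0]$ lies in $U_n$, and $V_n\cap V_{-n}=\emptyset$.

Suppose that no label lies both in $V_n$ at $x_n$ and in $V_{-n}$ at $x_{-n}$. Then some configuration $f$ agrees with $x_n$ on $V_n$ and with $x_{-n}$ on $V_{-n}$. The state $(f,\gamma(0))$ is joined to $x_n$ by a path with cursor in $U_n$. By $(*)$, it has $m$ within $O(1)$ of $\gamma(n)$. By symmetry it has $m$ within $O(1)$ of $\gamma(-n)$, which is absurd.

So there is such a label. Let $c$ be its position at $x_0$. If it did not move from $x_0$ to $x_n$, it would move from $x_0$ to $x_{-n}$. Then $c$ would lie both in $V_n$ and in $\nb_{E_1}(\gamma[-n,0])\subseteq U_n$. The same argument applies with the signs exchanged, so the label moves in both cases. Hence
\[
c\in\nb_{E_1}(\gamma[0,n])\cap\nb_{E_1}(\gamma[-n,0])\subseteq\nb_{3E_1}(\gamma(0)).
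\]
There are finitely many such labels, so one of them occurs for infinitely many $n$.

\begin{step}
There are $E_3,E_4$ with the following property. Suppose that, at some $x\in X$, the labels $\ell$ and $m$ have positions $a$ and $b$ with $d(a,b)>E_4$. Then for all large $n\in I$ and either sign, every path from $b$ to $\gamma(\pm n)$ meets $\nb_{E_3}(a)$.
\end{step}
Move the cursor towards $b$ within the leaf of $x$, stopping as soon as it is within $E$ of $b$. Cross to $X'$ and move the cursor onto $m$, which takes $O(1)$ steps. If $E_4$ is large, neither $\ell$ nor $m$ has moved. Call the resulting state $z\in X'$.

Obtain $z_n$ from $z$ by exchanging $m$ with the label at $q_n$. For large $|n|$, the states $z_n$ and $x'_n$ differ only inside a finite connected set that contains their cursors and is independent of $n$. By $(*)$ and Step~1, $\ell$ has the same position at $z_{\pm n}$ as at $x_{\pm n}$ for large $n\in I$. This position tends to infinity, so it is not $a$.

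If a path from $b$ to $\gamma(\pm n)$ avoided a large enough ball about $a$, the exchange could be made along it. By $(*)$, the label $\ell$ would then stay at $a$, a contradiction.

\begin{step}
The labels $\ell$ and $m$ are within $O(1)$ of each other at every $x\in X$.
\end{step}
Suppose that their positions $a$ and $b$ are far apart compared with $E,E_3,E_4$, and let $n\in I$ be large. By Step~2, a geodesic from $b$ to $\gamma(n)$ meets $\nb_{E_3}(a)$. So there is a path $\alpha$ from $a$ to $\gamma(n)$ that stays at distance at least $d(a,b)-E_3$ from $b$.

Start at the state $z$ of Step~2. Move the cursor towards $a$ within its leaf, stopping as soon as it is within $E$ of $a$. Cross to $X$, and exchange $\ell$ along $\alpha$ with the label at $\gamma(n)$. We reach a state of $X$ with $\ell$ at $\gamma(n)$ and $m$ still at $b$.

Apply Step~2 to this state. For large $n'\in I$, every path from $b$ to $\gamma(-n')$ meets $\nb_{E_3}(\gamma(n))$. But $n$ is large, so this fails for the path that follows a geodesic to $\gamma(0)$ and then follows $\gamma$.

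\medskip
Thus each label of $X'$ stays within $O(1)$ of a label of $X$. By symmetry the converse holds. Two distinct labels of the same group do not stay at bounded distance in all states. The two assignments are therefore mutually inverse, and they define $\lambda$.
\end{proof}

A subgroup $P$ of a finitely generated group $G$ forms a qi-characteristic collection $\{P\}$ exactly when two conditions hold~\cite[Theorem~2.9]{MS22}. First, $P$ has finite index in its commensurator. Second, every $(L,C)$-quasi-isometry of $G$ matches left cosets of $P$ with left cosets of $P$, in both directions, up to a Hausdorff distance depending only on $L$ and $C$.

\begin{corollary}\label{cor:characteristic}
If $P\le\Sh(B)$ is the stabilizer of $1\in B$, then $\{P\}$ is qi-characteristic.
\end{corollary}
\begin{proof}
The left cosets of $P$ are the sets $X_\ell=\{x: p_\ell x=\pi x\}$. The distance from $x$ to $X_\ell$ equals $d(\pi x,p_\ell x)$ up to a factor $2$. So distinct cosets are at infinite Hausdorff distance, and $P$ is its own commensurator. By \cref{thm:labels}, $\varphi(X_\ell)$ is at uniformly bounded Hausdorff distance from $X_{\lambda\ell}$.
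\end{proof}

\section{Groups quasi-isometric to lampshufflers}\label{sec:groups}

Let $H$ be a finitely generated group. Let $\kappa\colon H\to\Sh(B)$ be a quasi-isometry with $\kappa(1)=(\id,1)$, and let $\bar\kappa$ be a quasi-inverse. Constants may now depend on these data. For $g\in H$, abbreviate $\pi(g)=\pi(\kappa g)$ and $p_\ell(g)=p_\ell(\kappa g)$.

As in~\cite[\S4]{MS22}, the maps $x\mapsto\kappa(h\,\bar\kappa x)$ form a uniform quasi-action of $H$ on $\Sh(B)$. \Cref{thm:labels} assigns to each $h$ a uniform quasi-isometry $\beta_h$ of $B$ and a permutation $\lambda(h)$ of the labels. The permutation records the action of $h$ on the cosets $X_\ell$ up to finite Hausdorff distance. So $\lambda\colon H\to\Sym(B)$ is a homomorphism. Writing $h\ell$ for $\lambda(h)\ell$, we have
\begin{equation}\label{eq:equiv}
d\bigl(\pi(hg),\beta_h\pi(g)\bigr)=O(1),\qquad d\bigl(p_{h\ell}(hg),\beta_hp_\ell(g)\bigr)=O(1)
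\end{equation}
for all $h,g,\ell$.

\subsection{The action on labels}

We use the Jordan--Wielandt theorem: a primitive permutation group of an infinite set that contains a nontrivial finitary permutation contains the alternating group~\cite[\S3.3]{DM96}.

\begin{proof}[Proof of \cref{thm:structure}]
By \eqref{eq:equiv}, the distance from the label $g\ell$ to the cursor in $\kappa(g)$ is comparable to $d(1,\ell)$, up to uniform additive and multiplicative constants. So there is a finite set of labels $T_0$ with two properties. The labels in $gT_0$ are within $O(1)$ of the cursor of $\kappa(g)$. Also, $gT_0$ contains the label at the cursor and every label that moves when $g$ is replaced by a neighbor in the Cayley graph of $H$.

For a finite set $T\supseteq T_0$, let $O_T$ be the component of $1$ in the subgraph spanned by $\{g\in H: gT_0\subseteq T\}$. Put
\[
F_T=\{h\in H: hT=T,\ hO_T=O_T\}.
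\]
If $hT=T$, then $h$ permutes the components of this subgraph. So such an $h$ lies in $F_T$ as soon as it sends one point of $O_T$ into $O_T$. For $V\subseteq B$, let $\Bx(V)$ be the set of states with cursor in $V$ and configuration supported in $V$.

\setcounter{step}{0}
\begin{step}
We have $\kappa(O_T)\subseteq\Bx(T)$, and $F_T$ is a finite group. There is $R$ such that, if $V\ni1$ is finite and connected and $T\supseteq\nb_R(V)$, then $\bar\kappa(\Bx(V))$ and $\kappa^{-1}(\Bx(V))$ lie in $O_T$.
\end{step}
Along a path in $O_T$, only labels in $T$ move, and the label at the cursor is in $T$. This gives the inclusion. Hence $O_T$ is finite, and so is $F_T\subseteq O_T$.

The set $\Bx(V)$ is connected by \cref{lem:basic}\eqref{it:path}. Each of the elements in question is therefore joined to $1$ by a path in $H$ whose image under $\kappa$ stays within $O(1)$ of $\Bx(V)$. For $g$ on this path and $R$ large, the labels in $gT_0$ belong to $\nb_R(V)$.

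\begin{step}
The kernel of $\lambda$ is locally finite.
\end{step}
Given finitely many elements of the kernel, choose $V$ such that $\Bx(V)$ contains their images under $\kappa$. For $T=\nb_R(V)$, they all lie in $F_T$.

\begin{step}
The image of $\lambda$ contains a nontrivial finitary permutation.
\end{step}
Let $V$ be a large ball about $1$, of cardinality $n$. Put $T=\nb_R(V)$ and $W=\nb_1(T)$. For $\tau\in\Sym(V)$ let $h_\tau=\bar\kappa(\tau,1)\in O_T$, and define
\[ \iota_\tau\colon W\to B,\qquad \iota_\tau(q)=h_\tau^{-1}\bigl(\tau(q)\bigr).\]
By \eqref{eq:equiv}, $\iota_\tau$ is within $O(1)$ of $\beta_{h_\tau^{-1}}$. So it is $O(1)$-Lipschitz and moves $1$ by $O(1)$. The set $W$ is connected and has $O(n)$ elements, so there are only $e^{O(n)}$ such maps. Hence at least $n!\,e^{-O(n)}$ permutations $\tau$ give the same map.

If $\iota_\tau=\iota_{\tau'}$, then $h=h_{\tau'}h_\tau^{-1}$ fixes $W\setminus V$ pointwise and acts on $V$ as $\tau'\tau^{-1}$. It sends $h_\tau$ to $h_{\tau'}$, so $h\in F_T$. Let $F\le F_T$ be the pointwise stabilizer of $W\setminus V$. We have shown that its image in $\Sym(V)$ has index $e^{O(n)}$.

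Let $h\in F$ and $\ell\notin T$. Then $h\ell\notin T$, so $p_{h\ell}(h)=h\ell$ by Step~1. By \eqref{eq:equiv}, $h\ell$ is within $O(1)$ of $\beta_h(\ell)$. Thus $F$ acts on $B\setminus T$ by uniformly Lipschitz maps. In particular there is $N$, independent of $n$, with the following property: if $h\in F$ fixes $\ell\notin T$, then the $\langle h\rangle$-orbit of any neighbor of $\ell$ outside $T$ has at most $N$ points.

The largest divisor of $n!$ with no prime factor exceeding $N$ is at most $(N!)^n$. So for large $n$ there is $h\in F$ that acts nontrivially on $V$ and whose order is a power of a prime $p>N$. If $h$ fixes $\ell\notin T$, then it fixes the neighbors of $\ell$ outside $T$. Every component of $B\setminus T$ meets $W\setminus T$, which $h$ fixes. Hence $\lambda(h)$ is supported in $V$.

\begin{step}
The action of $H$ on the labels is primitive.
\end{step}
Let $a\ne b$ be labels, and let $x$ be a state in which both are within distance $1$ of the cursor. For any state $y$, some $h\in H$ sends $\bar\kappa x$ to $\bar\kappa y$. By \eqref{eq:equiv}, the labels $ha$ and $hb$ are within $O(1)$ of the cursor of $y$. The labels near the cursor of $y$ can be prescribed arbitrarily. So there is $N'$ such that every set of $N'$ labels contains an $H$-translate of $\{a,b\}$.

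Consider an invariant equivalence relation. If two distinct labels are equivalent, it has fewer than $N'$ classes. If two labels are inequivalent, every class has fewer than $N'$ elements. Since $B$ is infinite, these cannot both happen. As the action is nontrivial, it is transitive and primitive.

\medskip
By Steps~3 and~4 and the Jordan--Wielandt theorem, $\lambda(H)\supseteq\Alt(B)$. Finally, $\Alt(B)$ contains every finite group, so $H$ satisfies no law.
\end{proof}

\subsection{Houghton's second group}

\begin{proof}[Proof of \cref{thm:houghton}]
Let $B=\Z$. Put $K=\ker\lambda$ and $A=\lambda^{-1}(\Alt(\Z))$. By \cref{prop:cursor}, $\beta_h(c)=\pm c+\pi(h)+O(1)$. Passing to a subgroup of index at most two, which contains $A$, we may assume that the sign is always positive.

By \eqref{eq:equiv} with $g=1$, the permutation $\lambda(h)$ differs by a finitary permutation from a bijection within $O(1)$ of translation by $\pi(h)$. Hence
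\[
\chi(h)=|\N\setminus h\N|-|h\N\setminus\N|
\]
defines a homomorphism $H\to\Z$ that vanishes on $A$ and satisfies $\chi(h)=\pi(h)+O(1)$. Its image is $e\Z$ for some $e>0$. Choose $t$ with $\chi(t)=e$, and let $H_0=\ker\chi$.

Let $T$ be a finite set of at least three labels that contains $\N\mathbin\triangle t\N$ and meets $tT$. Choose a finite set $\Sigma\subset H_0$ whose $\langle t\rangle$-conjugates generate $H_0$ and which contains a lift of every $3$-cycle on $T$. Constants may now depend on $t$ and $\Sigma$. Define
\[
G_j=\langle t^i\Sigma t^{-i}:0\le i<j\rangle,\qquad K_j=K\cap G_j,\qquad \bar G_j=G_jA/A.
\]

\setcounter{step}{0}
\begin{step}
The product $|K_j|\,|\bar G_j|$ is bounded by a polynomial in $j$.
\end{step}
Each $g\in G_j$ is reached from $1$ by steps in $\{t\}^{\pm1}\cup\Sigma^{\pm1}$ along which $\chi$ stays in $[0,ej]$. So the configuration of $\kappa(g)$ is supported in $\nb_{O(1)}([0,ej])$, and its cursor is within $O(1)$ of $0$. Therefore $|G_j|\le O(1)\,(ej+O(1))!$.

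On the other hand, $\lambda(G_j)$ contains the alternating group of $\bigcup_{0\le i<j}t^iT$. This union contains $\N\mathbin\triangle t^j\N$, so it has at least $ej$ elements. Hence $|G_j|\ge|K_j|\cdot\frac12(ej)!\cdot|\bar G_j|$, and the step follows.

\begin{step}
The group $H_0/A$ is finite, and every element of $K$ commutes with a positive power of $t$.
\end{step}
A proper inclusion of finite groups at least doubles the order. By Step~1, there are infinitely many $j$ with $\bar G_{j+1}=\bar G_j$ and $K_{j+1}=K_j$. Since $tG_jt^{-1}\le G_{j+1}$, the element $t$ normalizes both finite groups for these $j$. Thus $\bar G_j=H_0/A$, and a power of $t$ centralizes $K_j$. Every element of $K$ has a $\langle t\rangle$-conjugate in $K_j$ for all large $j$.

\begin{step}
The group $K$ is finite.
\end{step}
Let $k\in K$ commute with $u=t^m$, where $m>0$. For $i>0$, the path from $k$ to $ku^i$ by steps $t$ has $\chi\ge0$. So $\kappa(k)$ and $\kappa(ku^i)$ agree to the left of $-E$, where $E$ is independent of $k$ and $i$. The same holds for $\kappa(1)$ and $\kappa(u^i)$.

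The distance from $\kappa(u^i)$ to $\kappa(ku^i)=\kappa(u^ik)$ is bounded as $i\to\infty$, while their cursors tend to $+\infty$. So these two states agree to the left of $-E$ for large $i$. Hence the configuration of $\kappa(k)$ is the identity to the left of $-E$. Using negative $i$, it is also the identity to the right of $E$. Its cursor is within $O(1)$ of $0$, so there are finitely many possibilities for $k$.

\medskip
It remains to identify the group. Let $u=t^m$ with $m$ large. Outside a finite set, $\lambda(u)$ is within $O(1)$ of translation by $em$, so it moves points to the right by a bounded amount. Every orbit therefore meets a fixed finite interval. Thus $\lambda(u)$ has finitely many orbits, and at least one is infinite.

Inserting the finite orbits into an infinite one changes $\lambda(u)$ by a finitary permutation. The result is conjugate in $\Sym(\Z)$ to translation by some integer $r\ge1$. Hence $\langle\FSym(\Z),\lambda(u)\rangle\cong\FSym(\Z)\rtimes r\Z$, which has index $r$ in $\Sh(\Z)$. This group contains $\lambda(A\langle u\rangle)$ with index at most two. By Steps~2 and~3, $A\langle u\rangle$ has finite index in $H$ and $\lambda$ has finite kernel. So $H$ is virtually isomorphic to $\Sh(\Z)$.
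\end{proof}

\section{Examples and a question}\label{sec:examples}

The first example shows that \cref{thm:houghton} does not extend to higher rank. The second shows that the kernel in \cref{thm:structure} can be infinite.

\begin{example}\label{ex:plane}
Let $\Omega=\Z^2\times\{0,1\}$. The group $J=\FSym(\Omega)\rtimes\Z^2$ is isomorphic to a subgroup of index two in $\Sh(\Z^2)$. Let $r$ exchange $(i,0,0)$ with $(i,0,1)$ for all $i\ge0$, and let $G=\langle J,r\rangle\le\Sym(\Omega)$.

Order the labels so that $(c,0)<(c,1)$ for all $c\in\Z^2$. An element of $G$ consists of a cursor and, at each $c\in\Z^2$, an unordered pair of labels with a bit $b(c)$ recording their order. The bits that occur are the finite sums of indicator functions of horizontal rays pointing to the right. Replacing $b(i,j)$ by $b(i,j)+b(i-1,j)$ therefore defines a bijection $G\to J$.

Each generator of $G$ changes the new data only near the cursor. Conversely, a change of the new data near the cursor is achieved by boundedly many generators of $G$. So $G$ is quasi-isometric to $\Sh(\Z^2)$.

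Every finite index subgroup of $G$ or $J$ has $\Alt(\Omega)$ as its unique minimal normal subgroup, and has no nontrivial finite normal subgroup. The quotient $J/\Alt(\Omega)$ is virtually abelian, whereas $G/\FSym(\Omega)\cong(\Z/2\wr\Z)\times\Z$. Hence $G$ is not virtually isomorphic to $\Sh(\Z^2)$.
\end{example}

\begin{example}
Let $B$ be non-amenable. By a theorem of Whyte~\cite{Wh99}, the projection $B\times\{0,1\}\to B$ is at bounded distance from a bijection. Grouping the positions in pairs accordingly, a configuration becomes an unordered pair of labels and a bit at each point of $B$. The same bijection turns one field of bits into two. So $\Sh(B)$ is quasi-isometric to
\[ H=\bigl((\Z/2)^{(B)}\times\FSym(B)\bigr)\rtimes B.\]
A subgroup of $\Sym(B)$ containing $\Alt(B)$ has no nontrivial abelian normal subgroup. Hence any homomorphism as in \cref{thm:structure} kills the infinite subgroup $(\Z/2)^{(B)}$.
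\end{example}

Our proof of \cref{thm:labels} uses \cref{lem:basic}, and we do not know a substitute for it in the Houghton groups on three or more rays. We leave those groups open.

\begin{question}
For $n\ge3$, does a point stabilizer in the Houghton group $H_n$ form a qi-characteristic collection? Is every finitely generated group quasi-isometric to $H_n$ virtually isomorphic to it?
\end{question}

\end{document}
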